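# The Exponential Cost of Definite Causal Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a decision problem about two $n$-qubit channels that the quantum switch solves with certainty, using one call to each channel. Circuits with a fixed or classically controlled order of calls need $\Theta(2^{n/4})$ calls to solve it with bounded error. We also prove that no finite number of calls simulates the switch exactly, even on a single qubit: with $k$ calls to one channel and $l$ to the other, the error is at least $1/(128k^2l^2)$. For each fixed $l$, this is optimal up to a constant. Both lower bounds come from treating a circuit as a context with holes and following its contour.

## 1. Introduction

An algorithm that queries black boxes is an incomplete process: a circuit with holes where the boxes will go. The holes of a circuit come in an order. Quantum theory also admits operations on boxes whose holes have no definite order. The basic example is the *quantum switch* [1], where a qubit coherently controls which of two boxes acts first.

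How many extra calls does a circuit need to make up for its definite order? For unitary boxes, one extra call simulates the switch [1]. For general channels, two questions have remained.

1. Does indefinite causal order give a superpolynomial query advantage for a decision problem, with bounded error?
2. Does some finite number of calls simulate the switch exactly?

We answer yes to the first and no to the second. We begin with the problem that gives the advantage.

### 1.1 A Commutation Test

Take a token on an $m\times m$ grid, carrying one bit $b$. Box $\mathcal A$ measures the row of the token, moves it to a random row, and flips $b$. Box $\mathcal B$ measures the column, moves the token to a random column, and applies the phase $(-1)^{\theta b}$. Both boxes are conjugated by the same unknown diagonal matrix of signs. The task is to find $\theta\in\{0,1\}$.

The Kraus operators of the two boxes commute if $\theta=0$ and anticommute if $\theta=1$. The switch therefore writes $\theta$ on its control qubit.

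A circuit would like to compare the route "$\mathcal A$, then $\mathcal B$" with the route "$\mathcal B$, then $\mathcal A$". To do so it must call some box twice, and the second call moves the token somewhere else. We prove that no strategy gets around this with fewer than order $\sqrt m$ calls.

### 1.2 Reasoning with Contours

The difficulty is that a circuit may have any number of holes and any amount of memory. We describe such circuits in the terminology of Earnshaw, Hefford and Román [2]. They make a process with holes, a *context*, into an algebraic object whose holes can be filled independently. Following Melliès and Zeilberger [3], they present a sequential decomposition by *spliced arrows*, and recover the composite by tracing the *contour* of the decomposition.

We consider a circuit composed with its own adjoint. The result is the contour of a chain of nested spliced arrows, and it can be simplified one hole at a time, from the inside out. The argument of the paper can be summarized as follows.

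> A circuit has an innermost hole and the switch has none. Calling the boxes more often does not remove this difference.

### 1.3 Related Work

*Advantages of indefinite order.* Chiribella [4] introduced the use of the switch to tell commuting from anticommuting operations. Araújo, Costa and Brukner [5] extended the test to many unitaries, where the advantage is at most quadratic; see also [6]. Guérin, Feix, Araújo and Brukner [7] found an exponential advantage for a different resource, communication. Abbott, Mhalla and Pocreau [8] studied Boolean functions under indefinite order. We know of no earlier superpolynomial query advantage for a decision problem.

*Simulating the switch.* The closest work is by Kristjánsson et al. [9] and Bavaresco et al. [10]. They prove that exact simulation on $n$ qubits needs exponentially many calls to one channel *when the other is called once*. By computer-assisted arguments they also exclude two calls to each channel, and they bound probabilistic and approximate simulation with a few calls. They conjecture that exact simulation remains exponentially costly when both channels may be called repeatedly. Theorem 5.1 proves this in the strongest form, since no finite number suffices. Corollary 4.5 shows that an exponential cost survives constant error.

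*Contexts and combs.* Circuits with holes are the quantum combs of [11], and their classically controlled version is due to Wechs et al. [12]. Their relation to lenses and profunctors is developed in [13, 14]. From [2] we use the terms context, splice and contour.

*Techniques.* Recording a random function in the Fourier basis is Zhandry's compressed oracle method [15]. Differentiating a circuit in its unitary input is used for lower bounds by Odake, Yoshida and Murao [16]. Our use of Bernstein's inequality belongs to the polynomial method [17]. Our upper bound for simulation is a direct application of port-based teleportation [18, 19].

### 1.4 Contributions

The main results are the exponential separation (Theorem 4.3, tight by Proposition 4.4) and the impossibility of exact simulation (Theorem 5.1).

Section 2 is expository. Section 3 isolates the property of contours that both proofs use. Section 4 treats the commutation problem. Section 5 treats simulation, and concludes that its cost is polynomial in the dimension and the inverse error, and no smaller (Theorem 5.5). Full proofs are in the appendices.

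## 2. Contexts and the Switch

Hilbert spaces are finite-dimensional, and channels are completely positive and trace preserving. We write $X,Z$ for the Pauli matrices. Throughout, $\mathcal A$ and $\mathcal B$ are channels on a space $H$ of dimension $d\geq 2$.

### 2.1 Sequential Contexts

**Definition 2.1 (Context).** A *context* $\mathcal C$ from $I$ to $O$ with $N$ holes is a sequence of channels
$$I\to M_1\otimes H,\qquad M_j\otimes H\to M_{j+1}\otimes H\quad(1\le j<N),\qquad M_N\otimes H\to O,$$
together with a label, $A$ or $B$, for each hole. We obtain a channel $\mathcal C(\mathcal A,\mathcal B)$ by inserting, on the factor $H$ between consecutive channels, the box that the label names. Each hole is one *call*.

In the terms of [2], this is an iterated sequential split of monoidal lenses. The memories $M_j$ are arbitrary. Dilating each channel, and carrying its environment along in the memory, gives a convenient representative.

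**Definition 2.2 (Splice).** A *splice* of $\mathcal C$ is such a dilation: a sequence of isometries $V_0,\dots,V_N$, the last with codomain $O\otimes F$, where $F$ is discarded. Filling its holes with operators on $H$ gives the multilinear map
$$W(G_1,\dots,G_N)=V_N\,G_N\,V_{N-1}\cdots V_1\,G_1\,V_0\;:\;I\to O\otimes F .$$
Identities on the memories are left implicit.

With $G_j$ ranging over the Kraus operators of the box in hole $j$, we have
$$\mathcal C(\mathcal A,\mathcal B)(\rho)=\sum_{G_1,\dots,G_N}\operatorname{tr}_F\big[\,W(G_1,\dots,G_N)\,\rho\,W(G_1,\dots,G_N)^\dagger\big].\tag{1}$$

**Remark 2.3 (Classical control).** A circuit may use measurement outcomes to choose which box to call next [12]. If it makes at most $N$ calls, it is reproduced by a context labelled $(AB)^N$. In each round, the chosen box receives the intended system. The other receives a fixed state, and its output is discarded. So our lower bounds extend to classically controlled order, with $N$ holes of each label.

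### 2.2 The Quantum Switch

**Definition 2.4 (Switch, [1]).** For operators $K,L$ on $H$, let
$$S(K,L)=|0\rangle\langle0|\otimes LK+|1\rangle\langle1|\otimes KL .$$
If $\mathcal A$ and $\mathcal B$ have Kraus operators $K_i$ and $L_j$, then $\mathsf{Sw}(\mathcal A,\mathcal B)$ is the channel on $\mathbb C^2\otimes H$ with Kraus operators $S(K_i,L_j)$.

Since $S$ is bilinear, this channel does not depend on the choice of Kraus operators, and it is affine in each of $\mathcal A$ and $\mathcal B$.

**Definition 2.5 (Error).** The *error* of a context $\mathcal C$ from $\mathbb C^2\otimes H$ to itself is
$$\sup_{\mathcal A,\mathcal B}\ \tfrac12\,\|\mathcal C(\mathcal A,\mathcal B)-\mathsf{Sw}(\mathcal A,\mathcal B)\|_\diamond .$$

**Lemma 2.6 (Padding).** *Let $2\le d'\le d$. A context of error $\varepsilon$ in dimension $d$ yields a context in dimension $d'$ with the same labels and error at most $\varepsilon$.*

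*Proof.* See Appendix A. ∎

## 3. The Contour of a Context

We now let fillings keep a private register. That is, we allow
$$G_j:H\otimes R_{j-1}\to H\otimes R_j,\qquad R_0=\mathbb C,$$
where the isometries $V_j$ act as the identity on the registers.

**Definition 3.1 (Contour).** Two fillings $G,G'$ of a splice determine $N$ spliced arrows, each with one hole,
$$V_{j-1}^\dagger\,G_j'^{\,\dagger}\ \square\ G_j\,V_{j-1}\qquad(1\le j\le N).$$
Nest each inside the previous one, and fill the last with $V_N^\dagger V_N=1$. The *contour* of this chain is the resulting composite, $W(G')^\dagger W(G)$.

Write $P_p(G)=V_{p-1}G_{p-1}\cdots G_1V_0$ for the part of the circuit that precedes hole $p$.

**Lemma 3.2 (Unwinding).** *Suppose that $G_j'^{\,\dagger}G_j=\lambda_j1$ is a scalar for every $j>p$. Then*
$$W(G')^\dagger W(G)=\Big(\prod_{j>p}\lambda_j\Big)\,P_p(G')^\dagger\,\big(G_p'^{\,\dagger}G_p\big)\,P_p(G).$$
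*If the hypothesis holds for every $j\geq1$, then $W(G')^\dagger W(G)=\big(\prod_j\lambda_j\big)1$.*

*Proof.* See Appendix A. ∎

We can also reduce a long context to a short one, by filling most of its holes with identities. Let $W_\varnothing=W(1,\dots,1)$. Let $W_s(K)$ have $K$ in hole $s$, and let $W_{s,t}(K,L)$ have $K$ in hole $s$ and $L$ in hole $t$, with identities elsewhere.

**Corollary 3.3 (Sliding).** *Let $K,L$ be Hermitian. Then*
$$W_\varnothing^\dagger\,W_{s,t}(K,L)=\begin{cases}W_t(L)^\dagger\,W_s(K)&\text{if }s<t,\\[2pt] W_s(K)^\dagger\,W_t(L)&\text{if }t<s.\end{cases}$$

*Proof.* See Appendix A. ∎

**Remark 3.4.** The switch obeys neither equation. The operator $S(1,1)^\dagger S(X,Z)=Z\otimes ZX$ acts on the control qubit. The operators $S(1,Z)^\dagger S(X,1)$ and $S(X,1)^\dagger S(1,Z)$ do not.

## 4. The Commutation Problem

We return to the example of Section 1.1. Write $[m]=\{1,\dots,m\}$ and $\Omega=[m]\times[m]\times\{0,1\}$. Let $H=\mathbb C^m\otimes\mathbb C^m\otimes\mathbb C^2$, with basis $|z\rangle$ for $z=(x,y,b)\in\Omega$. We call $x$ the *row* of $z$ and $y$ its *column*. When $m$ is a power of two, this is a system of $n=2\log_2m+1$ qubits, and $\sqrt m=2^{(n-1)/4}$.

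**Definition 4.1 (Commutation problem).** For $f:\Omega\to\{0,1\}$, let $D_f|z\rangle=(-1)^{f(z)}|z\rangle$. For $\theta\in\{0,1\}$, the channels $\mathcal A_f$ and $\mathcal B_{f,\theta}$ have Kraus operators
$$K_{x,x'}=\tfrac1{\sqrt m}\,D_f\big(|x'\rangle\langle x|\otimes1\otimes X\big)D_f,\qquad L_{y,y'}=\tfrac1{\sqrt m}\,D_f\big(1\otimes|y'\rangle\langle y|\otimes Z^\theta\big)D_f,$$
for $x,x',y,y'\in[m]$. The problem is to output $\theta$, given these two boxes and no other information about $f$ or $\theta$.

**Proposition 4.2.** *The switch solves the commutation problem with certainty, using one call to each box.*

*Proof.* Any two Kraus operators as above satisfy $KL=(-1)^\theta LK$. Hence $S(K,L)=Z^\theta\otimes LK$. A control qubit prepared in $|+\rangle$ ends in $Z^\theta|+\rangle$, and measuring it reveals $\theta$. ∎

### 4.1 The Lower Bound

Averaging over $f$ amounts to keeping a private register that holds a set of points of $\Omega$. Each call toggles the point where the token enters and the point where it leaves.

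If every call sends the token to an unoccupied row or column, the whole history can be read back from the register, starting at the innermost hole. Distinct histories then cannot interfere, and the phase that carries $\theta$ is invisible. Lemma 3.2 computes exactly what it costs to impose this condition.

**Theorem 4.3.** *Let $f$ and $\theta$ be uniform and independent. A context with $N$ holes outputs $\theta$ with probability at most*
$$\frac12+\frac N{\sqrt m}.$$
*In particular, success probability $2/3$ requires $N\ge\sqrt m/6$. With classically controlled order, it requires at least $\sqrt m/12$ calls.*

*Proof.* See Appendix B. ∎

### 4.2 Tightness and Consequences

**Proposition 4.4.** *A context with $2\lceil2\sqrt m\,\rceil+1$ holes outputs $\theta$ with probability at least $3/4$, for every $f$ and $\theta$.*

*Proof.* See Appendix B. ∎

So the problem takes two calls with indefinite order, and $\Theta(2^{n/4})$ calls with definite order.

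**Corollary 4.5.** *If $d\ge2m^2$, every context with $N$ holes simulates the switch with error at least $\frac12-N/\sqrt m$.*

*Proof.* By Lemma 2.6 we may take $d=2m^2$. By Proposition 4.2, a context of error $\varepsilon$ solves the commutation problem with probability at least $1-\varepsilon$. Apply Theorem 4.3. ∎

## 5. Simulation in Fixed Dimension

The previous section says nothing when the number of calls is large compared with the dimension. That regime needs a different use of the contour.

### 5.1 No Exact Simulation

Suppose one box is the identity and the other is slightly noisy. The switch then ignores its control qubit. An exact simulation must therefore ignore it too, in each branch where a single call suffers a Pauli error.

By sliding, the contour with two Pauli errors is a product of two such branches, so it also ignores the control. But these contours sum to the mixed derivative of the circuit on unitary inputs, and for the switch that derivative depends on the control. Making this quantitative gives the following bound.

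**Theorem 5.1.** *Let $d\ge2$ and $k,l\geq 1$. A context with $k$ holes labelled $A$ and $l$ holes labelled $B$, in any order, simulates the switch with error at least*
$$\frac1{128\,k^2l^2}.$$

*Proof.* See Appendix C. ∎

**Corollary 5.2.** *No circuit with fixed or classically controlled order and at most $N$ calls simulates the switch exactly. If it does so exactly upon a heralded success, with a probability that depends only on the boxes, then its worst-case failure probability is at least $1/(128N^4)$.*

*Proof.* Apply Remark 2.3 and Theorem 5.1 with $k=l=N$. Forgetting the herald turns failure probability at most $q$ into error at most $q$. ∎

### 5.2 Simulation by Programming

A box can be stored approximately in a quantum state. Once stored, it can be applied at either of two moments. We use the following published result.

**Theorem 5.3 (Port-based teleportation, [18, 19, 20]).** *For all $d$ and $k$, there is a state on $P\otimes H^{\otimes k}$ and a $k$-outcome measurement on $H\otimes P$ with the following property. Measuring the input together with $P$, and keeping the copy of $H$ named by the outcome, implements a depolarizing channel of entanglement fidelity $\gamma\ge1-(d^2-1)/k$. For $d=2$, one can achieve $\gamma=\cos^2\frac\pi{k+2}$.*

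**Proposition 5.4.** *With $\gamma$ as in Theorem 5.3, a context with $k$ holes labelled $A$ and one labelled $B$ simulates the switch with error at most $1-\gamma$.*

*Proof.* See Appendix D. ∎

**Theorem 5.5.** *Let $0<\varepsilon\le1/3$. Let $N(d,\varepsilon)$ be the least number of holes of a context that simulates the switch with error at most $\varepsilon$. Then*
$$\max\Big\{\tfrac16\big\lfloor\sqrt{d/2}\big\rfloor^{1/2},\ (8\varepsilon)^{-1/4}\Big\}\ \le\ N(d,\varepsilon)\ \le\ \frac{d^2}\varepsilon .$$
*For $d=2$ and fixed $l\ge1$, the least error with $k$ calls to one box and $l$ calls to the other is $\Theta(k^{-2})$.*

*Proof.* See Appendix D. ∎

## 6. Conclusions

On general channels, indefinite causal order is an exponentially valuable resource for a decision problem, and no finite number of calls replaces it exactly. Both facts follow from the way the contour of a sequential context unwinds from its last hole.

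Noise is essential to both results. They concern boxes whose environments are inaccessible, and they do not extend to unitary boxes, for which three calls simulate the switch.

### 6.1 Further Work

**Exponents.** For a qubit, the total number of calls needed for error $\varepsilon$ lies between the orders $\varepsilon^{-1/4}$ and $\varepsilon^{-1/2}$. For constant error in dimension $d$, it lies between the orders $d^{1/4}$ and $d^2$. We have not determined either exponent.

**Other processes.** Corollary 3.3 constrains any higher-order operation that a circuit simulates. It would be interesting to characterize the operations that admit an exact simulation with finitely many calls.

## References

1. G. Chiribella, G. M. D'Ariano, P. Perinotti, B. Valiron. Quantum computations without definite causal structure. *Phys. Rev. A* 88, 022318 (2013).
2. M. Earnshaw, J. Hefford, M. Román. The produoidal algebra of process decomposition. arXiv:2301.11867 (2023).
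3. P.-A. Melliès, N. Zeilberger. Parsing as a lifting problem and the Chomsky–Schützenberger representation theorem. *MFPS* (2022).
4. G. Chiribella. Perfect discrimination of no-signalling channels via quantum superposition of causal structures. *Phys. Rev. A* 86, 040301 (2012).
5. M. Araújo, F. Costa, Č. Brukner. Computational advantage from quantum-controlled ordering of gates. *Phys. Rev. Lett.* 113, 250402 (2014).
6. M. J. Renner, Č. Brukner. Reassessing the computational advantage of quantum-controlled ordering of gates. *Phys. Rev. Research* 3, 043012 (2021).
7. P. A. Guérin, A. Feix, M. Araújo, Č. Brukner. Exponential communication complexity advantage from quantum superposition of the direction of communication. *Phys. Rev. Lett.* 117, 100502 (2016).
8. A. A. Abbott, M. Mhalla, P. Pocreau. Quantum query complexity of Boolean functions under indefinite causal order. *Phys. Rev. Research* 6, L032020 (2024).
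9. H. Kristjánsson et al. Exponential separation in quantum query complexity of the quantum switch with respect to simulations with standard quantum circuits. arXiv:2409.18420 (2024).
10. J. Bavaresco et al. Simulating the quantum switch with quantum circuits is computationally hard. *Nature Communications* 16 (2025). arXiv:2409.18202.
11. G. Chiribella, G. M. D'Ariano, P. Perinotti. Theoretical framework for quantum networks. *Phys. Rev. A* 80, 022339 (2009).
12. J. Wechs, H. Dourdent, A. A. Abbott, C. Branciard. Quantum circuits with classical versus quantum control of causal order. *PRX Quantum* 2, 030335 (2021).
13. J. Hefford, C. Comfort. Coend optics for quantum combs. *Applied Category Theory* (2022).
14. J. Hefford, M. Wilson. A profunctorial semantics for quantum supermaps. *LICS* (2024).
15. M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO* (2019).
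16. T. Odake, S. Yoshida, M. Murao. Analytical lower bound on query complexity for transformations of unknown unitary operations. arXiv:2405.07625 (2024).
17. R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. *J. ACM* 48 (2001).
18. S. Ishizaka, T. Hiroshima. Asymptotic teleportation scheme as a universal programmable quantum processor. *Phys. Rev. Lett.* 101, 240501 (2008).
19. S. Ishizaka, T. Hiroshima. Quantum teleportation scheme by selecting one of multiple output ports. *Phys. Rev. A* 79, 042306 (2009).
20. S. Beigi, R. König. Simplified instantaneous non-local quantum computation with applications to position-based cryptography. *New J. Phys.* 13, 093036 (2011).

## Appendix A. Contexts and Contours

**Proof of Lemma 2.6.** Write $\mathbb C^d=\mathbb C^{d'}\oplus\mathbb C^{d-d'}$. Given a channel $\mathcal A$ on $\mathbb C^{d'}$ with Kraus operators $K_i$, let $\bar{\mathcal A}$ have Kraus operators $K_i\oplus0$ and $0\oplus1$.

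A fixed circuit implements $\bar{\mathcal A}$ with one call to $\mathcal A$. It measures which summand the input lies in. In the first case it passes the input to $\mathcal A$. In the second it calls $\mathcal A$ on a fixed state, discards the result, and returns the input.

On states supported in $\mathbb C^2\otimes\mathbb C^{d'}$, the channel $\mathsf{Sw}(\bar{\mathcal A},\bar{\mathcal B})$ agrees with $\mathsf{Sw}(\mathcal A,\mathcal B)$. Substitute the circuit above into every hole of the given context. Precompose with the inclusion of this subspace, and postcompose with a channel that retracts onto it. Composition with channels does not increase the diamond norm. ∎

**Proof of Lemma 3.2.** The centre of the contour is $V_N^\dagger V_N=1$. If $N>p$, removing it exposes $G_N'^{\,\dagger}G_N=\lambda_N1$. Extracting this scalar exposes $V_{N-1}^\dagger V_{N-1}=1$. Repeat until hole $p$ is reached or, for the last assertion, until no holes remain. ∎

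**Proof of Corollary 3.3.** Suppose $s<t$, and let $G$ have $K$ in hole $s$ and identities elsewhere. Apply Lemma 3.2 with $p=t$ and all $\lambda_j=1$. Since $1^\dagger L=L^\dagger1$, both sides equal $P_t(1,\dots,1)^\dagger\,L\,P_t(G)$. The other case is symmetric. ∎

## Appendix B. The Commutation Problem

**Proof of Theorem 4.3.** We may assume $N^2<m$, so that $2N-1<m$. The context has trivial input. Fix a splice, so that each filling $W(G)$ is a vector. Let $\rho_\theta$ be the output state, averaged over $f$.

*Step 1: a register for the average.* Let $R_j$ have orthonormal basis $|r,Q\rangle$. Here $r$ is a list of $j$ pairs of elements of $[m]$, and $Q\subseteq\Omega$ has at most $2j$ elements. Thus $R_0=\mathbb C$. We write $\triangle$ for symmetric difference.

Define $U_j^\theta:H\otimes R_{j-1}\to H\otimes R_j$ on basis vectors, with $z=(x,y,b)$. If hole $j$ is labelled $A$, put
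$$U_j^\theta|z\rangle|r,Q\rangle=\frac1{\sqrt m}\sum_{x'\in[m]}|z'\rangle\,\big|\,r\cdot(x,x'),\ Q\triangle\{z\}\triangle\{z'\}\big\rangle,\qquad z'=(x',y,1-b).$$
If it is labelled $B$, put
$$U_j^\theta|z\rangle|r,Q\rangle=\frac{(-1)^{\theta b}}{\sqrt m}\sum_{y'\in[m]}|z'\rangle\,\big|\,r\cdot(y,y'),\ Q\triangle\{z\}\triangle\{z'\}\big\rangle,\qquad z'=(x,y',b).$$
Each basis vector on the right determines both the summation index and the basis vector on the left. In particular, $U_j^\theta$ is an isometry. Let $\Psi_\theta=W(U_1^\theta,\dots,U_N^\theta)$, a unit vector.

We claim that $\rho_\theta$ is the reduced state of $\Psi_\theta$ on $O$. A *history* $\eta=(z_1,z_1',\dots,z_N,z_N')$ chooses, at each hole, a pair $z,z'$ of the form displayed for its label. It determines a list $r(\eta)$ and a set
$$Q(\eta)=\{z_1\}\triangle\{z_1'\}\triangle\cdots\triangle\{z_N\}\triangle\{z_N'\}.$$
Let $b(\eta)$ be the sum of the bits of the points $z_j$ at holes labelled $B$, and put
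$$v_\eta=m^{-N/2}\,W\big(|z_1'\rangle\langle z_1|,\dots,|z_N'\rangle\langle z_N|\big),\qquad w^\theta_{r,Q}=\sum_{\eta:\ r(\eta)=r,\ Q(\eta)=Q}(-1)^{\theta b(\eta)}v_\eta .$$
By multilinearity, $\Psi_\theta=\sum_{r,Q}w^\theta_{r,Q}\otimes|r,Q\rangle$.

Also by multilinearity, filling the holes with the Kraus operators indexed by $r$ gives
$$\sum_Q(-1)^{\sum_{z\in Q}f(z)}\,w^\theta_{r,Q}.$$
The signs for distinct sets $Q$ are orthogonal characters of $f$. Averaging (1) over $f$ therefore yields
$$\rho_\theta=\sum_{r,Q}\operatorname{tr}_F|w^\theta_{r,Q}\rangle\langle w^\theta_{r,Q}|,$$
which proves the claim.

*Step 2: restricting to fresh moves.* Consider a basis vector $|z\rangle|r,Q\rangle$ at hole $j$. The set $Q\cup\{z\}$ meets at most $2j-1$ rows and at most $2j-1$ columns.

If the hole is labelled $A$, choose a set of *exactly* $2j-1$ rows that includes every row meeting $Q\cup\{z\}$. If it is labelled $B$, choose columns in the same way. Make these choices independently of $\theta$. Define $\tilde U_j^\theta$ by deleting the chosen values of $x'$, or of $y'$, from the sum that defines $U_j^\theta$.

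Distinct input basis vectors produce disjoint sets of output basis vectors, and each input loses the same number of terms. Hence
$$(U_j^\theta)^\dagger\tilde U_j^\theta=(\tilde U_j^\theta)^\dagger\tilde U_j^\theta=\lambda_j1,\qquad\lambda_j=1-\frac{2j-1}m>0 .$$
Let $\tilde\Psi_\theta=W(\tilde U_1^\theta,\dots,\tilde U_N^\theta)$ and $\lambda=\prod_j\lambda_j$. Lemma 3.2 gives
$$\langle\Psi_\theta,\tilde\Psi_\theta\rangle=\|\tilde\Psi_\theta\|^2=\lambda\ \ge\ 1-\sum_{j=1}^N\frac{2j-1}m=1-\frac{N^2}m .$$
So the pure states $\Psi_\theta$ and $\tilde\Psi_\theta/\sqrt\lambda$ are at trace distance $\sqrt{1-\lambda}\le N/\sqrt m$.

*Step 3: reading back the history.* Call a history *fresh* if none of its moves was deleted in Step 2. Then
$$\tilde\Psi_\theta=\sum_{\eta\text{ fresh}}(-1)^{\theta b(\eta)}\,v_\eta\otimes|r(\eta),Q(\eta)\rangle .$$
We show that a fresh history is determined by $(r(\eta),Q(\eta))$.

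Suppose the last hole is labelled $A$, and let $(x,x')$ be the last entry of $r(\eta)$. Before this move, the stored set had no point in row $x'$, and $z_N$ does not lie in that row. So $z_N'$ is the unique point of $Q(\eta)$ in row $x'$. Together with $x$, it determines $z_N$. Toggling these two points recovers the set stored before the move.

If the last hole is labelled $B$, the same argument applies to columns. Induction on the number of holes now recovers all of $\eta$.

*Step 4: conclusion.* By Step 3, the register vectors in $\tilde\Psi_\theta$ are orthonormal. The reduced state of $\tilde\Psi_\theta/\sqrt\lambda$ on $O$ is therefore
$$\lambda^{-1}\sum_{\eta\text{ fresh}}\operatorname{tr}_F|v_\eta\rangle\langle v_\eta|,$$
which does not depend on $\theta$. By Step 2 and the triangle inequality, $\frac12\|\rho_0-\rho_1\|_1\le2N/\sqrt m$. Any measurement thus identifies a uniform $\theta$ with probability at most $\frac12+N/\sqrt m$.

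The statement about classical control follows from Remark 2.3. ∎

**Proof of Proposition 4.4.** Fix a row $x$, and put $g(y)=f(x,y,0)+f(x,y,1)$, with sums taken modulo two.

Call $\mathcal B_{f,\theta}$ on $|x\rangle|y\rangle|+\rangle$. Measure the column, and measure the last qubit in the basis $|\pm\rangle$. The outcome is a uniform column $y'$ together with the bit
$$\ell(y,y')=\theta+g(y)+g(y').$$

Do this once from a fixed column $y_1$, reaching $y_2$. With $t=\lceil2\sqrt m\,\rceil$, do it $t$ more times from $y_1$, reaching $u_1,\dots,u_t$, and $t$ times from $y_2$, reaching $u'_1,\dots,u'_t$. Whenever $u_i=u'_j$, we obtain
$$\ell(y_1,y_2)+\ell(y_1,u_i)+\ell(y_2,u'_j)=\theta .$$
The $t^2$ events $u_i=u'_j$ are pairwise independent, and each has probability $1/m$. By Chebyshev's inequality, the probability that none occurs is at most $m/t^2\le1/4$. ∎

## Appendix C. No Exact Simulation

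**Proof of Theorem 5.1.** By Lemma 2.6 we may take $d=2$. Let $\varepsilon$ be the error of the context, and fix a splice.

For $M:\mathbb C^4\to\mathbb C^4\otimes F$, use the norm $\|M\|^2=\frac14\operatorname{tr}M^\dagger M$, so that isometries have norm one. If $\Lambda$ is an operator on $\mathbb C^4$ of operator norm at most one, the Cauchy–Schwarz inequality gives
$$\big|\tfrac14\operatorname{tr}(\Lambda^\dagger M'^\dagger M)\big|\le\|M'\|\,\|M\|.\tag{2}$$
Put $\Gamma=S(X,Z)=Z\otimes ZX$. This unitary is orthogonal to every operator that acts as the identity on the control.

Below, $s$ ranges over the holes labelled $A$, and $t$ over those labelled $B$. We estimate in two ways the quantity
$$\Sigma=\sum_{s,t}\tfrac14\operatorname{tr}\big(\Gamma^\dagger\,W_\varnothing^\dagger\,W_{s,t}(X,Z)\big).$$

*Step 1: supports.* Let $\mathcal S$ be a space of operators on $\mathbb C^4$ that contains the Kraus operators of $\mathsf{Sw}(\mathcal A,\mathcal B)$. Let $\Pi$ be the orthogonal projection onto the complement of $\mathcal S\otimes F$. Summing over Kraus operators as in (1), we have
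$$\sum_{G_1,\dots,G_N}\|\Pi\,W(G_1,\dots,G_N)\|^2\le\varepsilon.\tag{3}$$
To see this, apply both channels to half of a maximally entangled state, which identifies operators isometrically with vectors. The output of the switch is supported in $\mathcal S$. The left side of (3) is the probability that the output of the context is found outside $\mathcal S$.

*Step 2: $\Sigma$ is close to zero.* Take
$$\mathcal A(\rho)=\big(1-\tfrac1k\big)\rho+\tfrac1kX\rho X,\qquad \mathcal B=\mathrm{id},\qquad \mathcal S=\operatorname{span}\{1\otimes 1,\ 1\otimes X\}.$$
Decompose orthogonally $W_s(X)=J_s+E_s$, with $J_s\in\mathcal S\otimes F$ and $E_s=\Pi\,W_s(X)$.

In (3), the term with a single $X$ at hole $s$ has weight $\frac1k(1-\frac1k)^{k-1}\ge\frac1{ek}$, where $0^0=1$. So $\sum_s\|E_s\|^2\le ek\varepsilon$, and therefore
$$\sum_s\|E_s\|\le k\sqrt{e\varepsilon}.$$
Exchanging the roles of the boxes, we likewise obtain $W_t(Z)=J_t+E_t$, where
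$$J_t\in\operatorname{span}\{1\otimes 1,\ 1\otimes Z\}\otimes F,\qquad \sum_t\|E_t\|\le l\sqrt{e\varepsilon}.$$

If $s<t$, Corollary 3.3 gives
$$W_\varnothing^\dagger W_{s,t}(X,Z)=W_t(Z)^\dagger W_s(X)=J_t^\dagger J_s+J_t^\dagger E_s+E_t^\dagger W_s(X).$$
The first summand acts as the identity on the control, so it is orthogonal to $\Gamma$. By (2), the $(s,t)$ term of $\Sigma$ has modulus at most $\|E_s\|+\|E_t\|$. The case $t<s$ is symmetric. Summing over all pairs,
$$|\Sigma|\le2kl\sqrt{e\varepsilon}.\tag{4}$$

*Step 3: $\Sigma$ is close to one.* For real $\alpha,\beta$, let $W^{\alpha,\beta}$ have $e^{i\alpha X}$ in every hole labelled $A$, and $e^{i\beta Z}$ in every hole labelled $B$. The switch of these two unitary channels has the single Kraus operator
$$S^{\alpha,\beta}=\cos\alpha\cos\beta\,1+i\sin\alpha\cos\beta\,(1\otimes X)+i\cos\alpha\sin\beta\,(1\otimes Z)-\sin\alpha\sin\beta\,\Gamma .$$
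By (3), there are orthogonal decompositions
$$W^{\alpha,\beta}=S^{\alpha,\beta}\otimes\varphi+E,\qquad W_\varnothing=1\otimes\varphi_0+E_0,$$
where $\varphi,\varphi_0\in F$ have norm at most one, and $\|E\|,\|E_0\|\le\sqrt\varepsilon$.

Let $\Lambda=\cos\alpha\cos\beta\,\Gamma+\sin\alpha\sin\beta\,1$. Its operator norm is at most one, and $\operatorname{tr}(\Lambda^\dagger S^{\alpha,\beta})=0$. Define
$$h(\alpha,\beta)=\tfrac14\operatorname{tr}\big(\Lambda^\dagger\,W_\varnothing^\dagger\,W^{\alpha,\beta}\big).$$
We can expand
$$W_\varnothing^\dagger W^{\alpha,\beta}=\langle\varphi_0,\varphi\rangle\,S^{\alpha,\beta}+E_0^\dagger(S^{\alpha,\beta}\otimes\varphi)+W_\varnothing^\dagger E .$$
The first summand contributes nothing to $h$, so (2) gives $|h(\alpha,\beta)|\le2\sqrt\varepsilon$ for all $\alpha,\beta$.

By multilinearity, $h$ is a trigonometric polynomial of degree at most $k+1$ in $\alpha$ and at most $l+1$ in $\beta$. Bernstein's inequality states that $\sup|p'|\le\nu\sup|p|$ for a trigonometric polynomial $p$ of degree at most $\nu$. Applying it once in each variable,
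$$|\partial_\alpha\partial_\beta h(0,0)|\le2(k+1)(l+1)\sqrt\varepsilon .$$

We now compute this derivative. At the origin, $\Lambda=\Gamma$, its first derivatives vanish, and $\partial_\alpha\partial_\beta\Lambda=1$. Also $W^{0,0}=W_\varnothing$ and $\partial_\alpha\partial_\beta W^{\alpha,\beta}=-\sum_{s,t}W_{s,t}(X,Z)$ there. Hence $\partial_\alpha\partial_\beta h(0,0)=1-\Sigma$, and
$$|1-\Sigma|\le2(k+1)(l+1)\sqrt\varepsilon\le8kl\sqrt\varepsilon.\tag{5}$$

*Step 4: conclusion.* Adding (4) and (5) gives $1\le(8+2\sqrt e)\,kl\sqrt\varepsilon$. Since $(8+2\sqrt e)^2<128$, the theorem follows. ∎

## Appendix D. Simulation by Programming

**Proof of Proposition 5.4.** Let $\mathcal T$ be the channel of Theorem 5.3. Being depolarizing with entanglement fidelity $\gamma$, it has the form $\gamma\,\mathrm{id}+(1-\gamma)\mathcal T'$ for some channel $\mathcal T'$.

Prepare the resource state, and call $\mathcal A$ on each of its $k$ copies of $H$. Teleporting an input through the resulting state implements $\mathcal A\circ\mathcal T$. This is because the calls commute with the measurement, and the unselected copies are discarded.

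The teleportation step is a fixed channel. Dilate it to a unitary $U$ on $H\otimes P'$, where $P'$ holds the whole resource state and an ancilla. After the calls, $P'$ is in some state $\sum_aq_a|a\rangle\langle a|$. With $c$ ranging over a basis of $P'$, the operators
$$K'_{a,c}=\sqrt{q_a}\,\langle c|U|a\rangle$$
are Kraus operators for $\mathcal A\circ\mathcal T$.

Now apply $U$ coherently controlled on $|0\rangle$, call $\mathcal B$ on $H$, apply $U$ controlled on $|1\rangle$, and discard $P'$. This circuit has Kraus operators $S(K'_{a,c},L_j)$, where the $L_j$ are those of $\mathcal B$. It therefore implements
$$\mathsf{Sw}(\mathcal A\circ\mathcal T,\mathcal B)=\gamma\,\mathsf{Sw}(\mathcal A,\mathcal B)+(1-\gamma)\,\mathsf{Sw}(\mathcal A\circ\mathcal T',\mathcal B),$$
and its error is at most $1-\gamma$. ∎

**Proof of Theorem 5.5.** The first lower bound is Corollary 4.5 with $m=\lfloor\sqrt{d/2}\rfloor$.

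For the second, observe that a context that never calls one of the boxes has error at least $1/2$. Indeed, take the other box to be the identity, and compare two unitaries that send $|0\rangle$ to orthogonal states. So we may assume $k,l\ge1$. With $N=k+l$ we have $kl\le N^2/4$, and Theorem 5.1 gives $\varepsilon\ge1/(8N^4)$.

For the upper bound, apply Proposition 5.4 with $k=\lceil(d^2-1)/\varepsilon\rceil$. Since $\varepsilon\le1/3$, we have $k+1\le d^2/\varepsilon$.

Finally, let $d=2$ and fix $l\geq1$. Unused holes can be given a fixed state, so Theorem 5.1 and Proposition 5.4 place the least error between $1/(128k^2l^2)$ and $\sin^2\frac\pi{k+2}$. ∎
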